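\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\ca}[1]{\mathcal{#1}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\Fp}{\overline{\mathbb{F}}_p}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\UU}{\mathsf{U}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Bigness of the biextension bundle]{Bigness of the biextension bundle and the relative Bogomolov conjecture for curves in positive characteristic}
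\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ be a section of a family of abelian varieties over a surface in characteristic $p>0$. We show that the pullback along $P$ of the invariant adelic line bundle, the algebraic counterpart of the biextension bundle, is big unless $P$ comes from an elliptic scheme or from a family over a curve. As an application we prove the relative Bogomolov conjecture for curves over one-variable function fields of positive characteristic. This includes the analogue over these fields of S.~Zhang's conjecture on small specializations, in every relative dimension.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Small specializations}

We begin with the diophantine question behind our results. Let $K$ be a number field, or the function field of a smooth projective curve $B$ over an algebraically closed field $k$. Let $S$ be a smooth connected curve over $\ov K$, let $\ca A\to S$ be an abelian scheme with a symmetric relatively ample line bundle, and let $P$ be a section. The fiberwise N\'eron--Tate height defines a function
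\[ h\colon S(\ov K)\to\mathbb R_{\ge0},\qquad h(s)=\hat h(P(s)). \]
For an elliptic scheme this function usually has infinitely many zeroes. S.~Zhang \cite[\S4]{zhang} proposed that in higher relative dimension it stays away from zero.

\begin{conjecture}[Zhang]\label{con:zhang}
Let $K$ be a number field. Assume that $\ca A$ is not isotrivial, that its generic fiber is geometrically simple of dimension at least two, and that $P$ is not torsion. Then $\{s : h(s)<\epsilon\}$ is finite for some $\epsilon>0$.
\end{conjecture}

This is the basic one-dimensional case of the relative Bogomolov conjecture, as formulated by Dimitrov, Gao and Habegger \cite{dgh}. The corresponding statement about zeroes of $h$ is known in characteristic zero, by work starting with Masser and Zannier \cite{mz} and extended to all dimensions by Gao and Habegger \cite{gh}. For small values of $h$, the isotrivial case is the classical Bogomolov conjecture. Products of elliptic schemes were treated by DeMarco and Mavraki \cite{dm} and by K\"uhne \cite{kuhne}.

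\subsection{The biextension bundle}

When $K$ is a function field, $S$ spreads out to a surface $U$ over $k$. The question then concerns the positivity of a line bundle on this surface.

Suppose first that $k=\mathbb C$. Pulling back the Poincar\'e bundle along $P$ and its image under a polarization gives a line bundle on $U$ with the biextension metric. It has a Lear extension to every normal crossings compactification of $U$. These extensions need not be compatible with blowing up, because the height can jump at the crossings \cite{hain}. Burgos Gil, Holmes and de Jong \cite{bhj} determined the singularities of the metric, proved that the jump is effective, and deduced that the Lear extensions have non-negative degree on curves meeting $U$. Taken over all compactifications, the Lear extensions form one nef object $L(P)$. It can be viewed as a b-divisor \cite{bkk}, or as the pullback of the invariant adelic line bundle of Yuan and Zhang \cite{yz}.

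To bound $h$ from below one needs $L(P)$ to be big, that is, $L(P)^2>0$. Over $\mathbb C$ this holds when the curvature form has rank two somewhere \cite[\S6.2]{yz}. Gao \cite{gao} determined when that happens, using the Betti map and the Ax--Schanuel theorem.

In characteristic $p$ the bundle $L(P)$ still exists and is nef, but there is no curvature form and no Betti map. When $\ca A$ is constant over $S$, the lower bound for $h$ is the geometric Bogomolov conjecture for curves, proved by Yamaki \cite{yamaki}. Xie and Yuan \cite{xy} extended it to all subvarieties, and Lin, Lu and Yap \cite{lly} proved uniform height gaps. These proofs add together different points of the subvariety, which is impossible when the points lie in different fibers. We are not aware of an earlier result on small values of $h$ for varying families in characteristic $p$.

\subsection{Statement of the main results}

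From now on $k$ is an algebraically closed field of characteristic $p>0$. Let $F$ be the function field of a surface over $k$, let $A$ be an abelian variety over $F$, and let $P\in A(F)$. Homomorphisms and abelian subvarieties are taken over $\ov F$ unless stated otherwise. A point of $A$ is \emph{constant} if it is the image of a $k$-point under a homomorphism from an abelian variety defined over $k$.

\begin{definition}
The point $P$ is \emph{of elliptic type} if, for some $m\ge1$, the point $mP$ is the sum of a constant point and a point on an abelian subvariety of dimension at most one.

The point $P$ \emph{descends to a curve} if $mP=\varphi(P_0)$ for some $m\geq 1$, where $P_0\in A_0(F_0)$ is a point of an abelian variety over an algebraically closed field $k\subset F_0\subset\ov F$ of transcendence degree one over $k$, and $\varphi\colon A_0\to A$ is a homomorphism.

In either case we call $P$ \emph{special}.
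\end{definition}

\begin{theorem}\label{thm:big}
We have $L(P)^2>0$ if and only if $P$ is not special.
\end{theorem}

There is no restriction on $p$, on the Newton polygon or the endomorphisms of $A$, or on its reduction.

Now let $K=k(B)$, and let $\ca A\to S$, $P$ and $h$ be as above. The field $\ov K(S)$ has transcendence degree two over $k$, so the definition applies to the generic fiber.

\begin{theorem}\label{thm:small}
If $P$ is not special, then there is an $\epsilon>0$ such that $\{s\in S(\ov K) : h(s)<\epsilon\}$ is finite.
\end{theorem}

Both exceptions are needed. The first one is also present over number fields. The second one accounts for families defined over $k$, for which $h$ vanishes on all $k$-points. We obtain the following analogue of Conjecture \ref{con:zhang}.

\begin{corollary}\label{cor:zhang}
Assume that the generic fiber of $\ca A$ is geometrically simple of dimension at least two, and is not isogenous to an abelian variety defined over a field of transcendence degree at most one over $k$. If $P$ is not torsion, then $\{s : h(s)<\epsilon\}$ is finite for some $\epsilon>0$.
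\end{corollary}

\begin{example}
Let $p\ne2$, and let $a,b\in\ov K\setminus\{0,1\}$ be distinct and not both in $k$. On the curve $y^2=x(x-1)(x-s)$ consider points with $x=a$ and $x=b$. Their fields of definition ramify at $s=a$ and at $s=b$ respectively, so they are independent. The pair does not descend to a curve, because $k(s,a,b)$ has transcendence degree two. Hence the sum of their heights is bounded away from zero for all but finitely many $s\in\ov K$.
\end{example}

Our method does not prove Conjecture \ref{con:zhang} over number fields, since it uses that multiplication by $p^a$ vanishes to order $p^a$ at the origin. Nor does it treat the relative Bogomolov conjecture for subvarieties of dimension greater than one.

\subsection{Overview of the paper}

Section \ref{sec:prelim} recalls the construction of $L(P)$ and the description of the height jump by degeneration data.

Section \ref{sec:tech} contains the main new step. Suppose that $L(P)^2=0$ and that $P$ generates an abelian variety of dimension at least two without constant part. We show that every zero of $P$ lies on a curve along which $P$ is torsion. The proof intersects an effective class with a nef class, obtained by pulling back along two different $p$-power multiples of $P$.

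Section \ref{sec:proofs} proves the main results. Over $\Fp$ every closed point is a zero of a multiple of $P$. Applying the main step at the boundary, we show that the height cannot jump. Then $L(P)$ is an ordinary $\qq$-line bundle, and the torsion curves give a fibration. General $k$ is reached by specialization.

Several ingredients have precedents. The plan of turning a vanishing height into a large supply of torsion goes back to Zhang's work on tori and is central in \cite{xy}. The use of Frobenius to make an auxiliary function small goes back to Dobrowolski \cite{dob}. The Hecke correspondence at a cusp in Section \ref{sec:nojump} is in the spirit of Chai \cite{chai}, and the Kummer theory in Section \ref{sec:general} follows Ribet \cite{ribet}.

\section{Preliminary results}\label{sec:prelim}

We write $g=\dim A$ and fix a symmetric ample rigidified line bundle $\ca L$ on $A$. We freely replace $F$ by a finite extension, which multiplies all intersection numbers by its degree. We say that $P$ \emph{generates} $A$ if $\zz P$ is Zariski dense in $A$. We call $A$ \emph{traceless} if every homomorphism to $A$ from an abelian variety defined over $k$ is zero.

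\subsection{The invariant adelic line bundle}\label{sec:adelic}

A \emph{model} is a smooth projective surface $W$ with function field $F$ over which $A$ extends to a semi-abelian scheme $\pi\colon G\to W$. Models exist after a finite extension \cite{fc}, and the blow-up of a model at a point is a model. We identify divisor classes with their pullbacks to blow-ups. Let $D$ be an effective divisor such that $G$ is abelian over $U=W\setminus D$. Points of $A(F)$ extend to sections over $U$.

The bundle $\ca L$ has a unique rigidified extension to $G$. This extension is relatively ample and satisfies $[n]^*\ca L\simeq\ca L^{n^2}$ \cite[Ch.~II and VI]{mb}. After replacing $\ca L$ by a power, we can choose a normal projective variety $\ov G$ over $W$ containing $G$ as a dense open subset, an ample line bundle $\ca M$ on $\ov G$, and a very ample divisor $H$ on $W$, such that:
\begin{enumerate}
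\item $\ca M|_G\simeq\ca L\otimes\pi^*\ca O(H)$;
\item $\ca M\otimes\ca I$ is globally generated, where $\ca I$ is the ideal of the zero section;
\item the conormal bundle $\omega=\ca I/\ca I^2$ is a subsheaf of $\ca O(H)^{\oplus g}$.
\end{enumerate}
For $Q\in A(F)$ let $M(Q)$ be the pullback of $\ca M$ to a blow-up of $W$ on which $Q$ becomes a morphism to $\ov G$. This is a nef class.

The class $[2]^*(\ca M-H)-4(\ca M-H)$ is trivial over $U$. Tate's telescoping argument therefore gives a constant $c$ such that, for all $Q$ and $n$, the class
\[ 4^{-n}\big(M(2^nQ)-H\big)-\big(M(Q)-H\big) \]
is represented by a $\qq$-divisor lying between $-cD$ and $cD$. Hence
\[ L(Q)=\lim_{n\to\infty}4^{-n}M(2^nQ) \]
exists as a nef adelic line bundle on $U$. It is the pullback along $Q$ of the invariant bundle of \cite[Theorem 6.1.1]{yz}. Its intersection numbers are the limits of those of $4^{-n}M(2^nQ)$. It depends only on $(A,\ca L,Q)$, is additive in $\ca L$, is compatible with homomorphisms, and satisfies $L(nQ)=n^2L(Q)$.

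We write $\alpha\preceq\beta$ if $\alpha\cdot\xi\le\beta\cdot\xi$ whenever $\xi$ is a nef class or a curve meeting $U$. Adding the same very ample class of $W$ to $\ca M$ and to $H$ does not change $c$, so we may assume that $H-cD$ is ample. Then
\begin{equation}\label{eq:tate}
L(Q)\preceq M(Q)\preceq L(Q)+2H\qquad\text{for all }Q\in A(F).
\end{equation}
For a curve $Y$ meeting $U$, the number $L(Q)\cdot Y$ is by construction the N\'eron--Tate height of $Q|_Y$ over $k(Y)$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item If $L(P)^2=0$, then $L(\psi(P))^2=0$ for every homomorphism $\psi\colon A\to A'$ and every symmetric ample bundle $\ca L'$ on $A'$.
\item Let $f$ be the fiber class of a dominant morphism from a model to a curve $C$. If $L(P)\cdot f=0$, then $P$ descends to a curve.
\end{enumerate}
\end{lemma}

\begin{proof}
For large $n$ the bundle $n\ca L-\psi^*\ca L'$ is ample, so $nL(P)-L(\psi(P))$ is nef. This gives (1).

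For (2) we may assume that $k(C)$ is algebraically closed in $F$. Then $L(P)\cdot f$ is the N\'eron--Tate height of $P$ for the function field $F/k(C)$. By the Lang--N\'eron theorem \cite[Theorem 9.15]{conrad}, a point of height zero is the sum of a torsion point and the image of an $\ov{k(C)}$-point of the trace.
\end{proof}

\subsection{Multiples of a point}

Multiplication by $p$ on a smooth commutative group scheme in characteristic $p$ factors through the relative Frobenius. Hence the ideal of the zero section satisfies
\begin{equation}\label{eq:frob}
[N]^{-1}\ca I\cdot\ca O_G\subset\ca I^{N}\qquad\text{if $N$ is a power of $p$.}
\end{equation}

\begin{lemma}\label{lem:dense}
If $A$ is traceless and $P$ generates $A$, then every infinite subset of $\zz P$ is Zariski dense in $A$.
\end{lemma}

\begin{proof}
By Hrushovski's theorem \cite{hru}, in a traceless abelian variety the Zariski closure of a subset of a finitely generated group is a finite union of translates of abelian subvarieties. One of these translates contains two multiples of $P$. The corresponding abelian subvariety contains a non-zero multiple of $P$, so it equals $A$.
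\end{proof}

\subsection{Degenerations and the height jump}\label{sec:degen}

Let $x\in D$ be a closed point. Put $R=\widehat{\ca O}_{W,x}$, with maximal ideal $\mm$, and let $R^\circ$ be obtained from $R$ by inverting an equation of $D$. A \emph{trait at $x$} is a local homomorphism from $R$ to a complete discrete valuation ring $V$ that does not kill this equation. We denote the valuation of $V$ by $v$ and its fraction field by $\Omega$.

\begin{proposition}\label{prop:unif}
Suppose that $A$ is principally polarized, with a full level structure of level at least $3$ and prime to $p$. There is a model $W$, with $D$ a strict normal crossings divisor, carrying the following data at every closed point $x\in D$:
\begin{itemize}
\item[-] an extension $\wt G$ of an abelian scheme over $R$ by a split torus $T$ with character group $\Lambda$;
\item[-] a homomorphism $\iota\colon\Lambda\to\wt G(R)+T(R^\circ)$ and a point $\wt P\in\wt G(R)+T(R^\circ)$.
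\end{itemize}
For every trait $V$ at $x$, the pair $(\wt G_V,\iota)$ is the Raynaud uniformization of $A_\Omega$, the polarization corresponds to the identity of $\Lambda$, and $P$ is the class of $\wt P$ in $A(\Omega)=\wt G(\Omega)/\iota(\Lambda)$.
\end{proposition}

\begin{proof}
Take a toroidal compactification of the universal abelian scheme \cite[VI.1]{fc}. Choose $W$ so that the moduli map of $(A,P)$ extends to a morphism to it, and so that the preimage $D$ of the boundary has strict normal crossings. Along its boundary the compactification is formally the quotient by the periods of a relatively complete model of the universal Raynaud extension \cite[III, IV.5.7, VI.1]{fc}. Its completed local rings therefore carry the stated data, with $\wt P$ the tautological point. We pull these data back to $R$.
\end{proof}

The uniformization identifies $G(V)$ with $\wt G(V)$, compatibly with reduction. The form $(\gamma,\gamma')\mapsto v(\gamma'(\iota(\gamma)))$ on $\Lambda$ is symmetric and positive definite. In particular $\iota(\Lambda)\cap\wt G(V)=0$.

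Suppose that $R=k[[s,t]]$ and that $D$ is given by $st=0$. Taking orders along the two branches, we obtain from $\iota$ two maps $\beta_1,\beta_2\colon\Lambda\to\Hom(\Lambda,\zz)$, and from $\wt P$ two elements $a_1,a_2\in\Hom(\Lambda,\zz)$. For $m=(m_1,m_2)\in\qq_{>0}^2$ put
\[ \beta(m)=m_1\beta_1+m_2\beta_2,\qquad a(m)=m_1a_1+m_2a_2,\qquad y(m)=\beta(m)^{-1}a(m). \]
Thus $y(m)\in\Lambda_\qq$. If only one branch passes through $x$, the same definitions give a constant $y$.

\begin{definition}
The height \emph{jumps} at $x$ if $y$ is not constant.
\end{definition}

This is equivalent to the non-linearity of $a(m)^t\beta(m)^{-1}a(m)$, which over $\mathbb C$ is the recession function of the biextension metric computed in \cite{bhj}.

\begin{lemma}\label{lem:extend}
If the height jumps nowhere on $W$, then a positive multiple of $P$ extends to a section of $G$ over a blow-up of $W$.
\end{lemma}

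\begin{proof}
A multiple of $P$ extends over the generic points of $D$, because the component groups there are finite. It then extends outside a finite subset of $D$. Let $x$ be in this subset, and choose $n\ge1$ with $ny\in\Lambda$. Then $n\wt P-\iota(ny)\in\wt G(R)$, so $nP\in G(V)$ for every trait at $x$.

Take a common multiple $Q$ of the points so obtained, and resolve the rational map $Q\colon W\dashrightarrow\ov G$. Through each exceptional closed point there passes a germ of a curve meeting $U$. This germ defines a trait, so the point is mapped into $G$.
\end{proof}

\section{Torsion curves}\label{sec:tech}

\subsection{Statement of the technical lemma}

We write $L=L(P)$ and work under the following hypothesis. It is preserved when $P$ is replaced by a positive multiple, and does not depend on the model.

\begin{assumption}\label{ass}
The abelian variety $A$ is traceless of dimension $g\ge2$, the point $P$ generates $A$, and $L^2=0$, $L\cdot H>0$.
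\end{assumption}

\begin{theorem}\label{thm:tech}
Under Assumption \ref{ass}, let $x$ be a closed point of a model $W$. Suppose that $P$ extends to a section of $G$ near $x$, with $P(x)=0$. Then for some $b\ge0$ the section $p^bP$ vanishes along a curve through $x$.
\end{theorem}

The point $x$ is allowed to lie on $D$. In the proof, $r$ is a large integer and
\[ n=5r,\qquad \delta=4^{-n}=2^{-10r},\qquad \epsilon=2^{-4r}. \]
These choices ensure that $\epsilon^3/\delta\to0$ and $\delta/\epsilon^2\to0$ as $r\to\infty$. The constants $c_1,c_2$ below depend only on $L\cdot H$ and $H^2$.

\subsection{An auxiliary section}

Let $W'\to W$ be a blow-up on which $M(2^nP)$ is defined, and put $M=\delta M(2^nP)+\delta H$. This class is nef, and \eqref{eq:tate} gives
\begin{equation}\label{eq:M}
L+\delta H\preceq M\preceq L+3\delta H .
\end{equation}
Put $G'=G\times_WW'$. Choose a normal projective compactification $\ov G{}'$ of $G'$ with morphisms $\pi'\colon\ov G{}'\to W'$ and $\mu\colon\ov G{}'\to\ov G$. Here $\pi'$ extends the projection, and $\mu$ extends the composite of $G'\to G$ with $[2^n]$. The $\qq$-line bundle
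\[ \ca B=\delta\,\mu^*\ca M+\pi'^*M \]
is nef. Its restriction to $G'$ is $\ca L+\pi'^*(M+\delta H)$.

\begin{lemma}\label{lem:aux}
Let $r$ be sufficiently large. Then for large $d$ divisible by $4^n$ there is a non-zero section $\theta\in H^0(\ov G{}',d\ca B)$ vanishing to order at least $\epsilon d$ along the zero section of $G'$.
\end{lemma}

\begin{proof}
Both summands of $\ca B$ are nef. Moreover $(\ca L^g)\ge g!$ on $A$, and $M^2\ge2\delta\,L\cdot H$ by \eqref{eq:M}. Hence
\[ \ca B^{g+2}\ge\binom{g+2}{2}(\ca L^g)\,M^2\ge(g+2)!\;\delta\,L\cdot H . \]
The asymptotic Riemann--Roch theorem for nef line bundles \cite[VI.2.15]{kollar} gives
\begin{equation}\label{eq:sections}
h^0(\ov G{}',d\ca B)\ge\delta\,(L\cdot H)\,d^{g+2}+o(d^{g+2}).
\end{equation}

Next we count conditions. A section vanishing to order at least $j$ has its term of order $j$ in
\[ H^0\big(W',\operatorname{Sym}^j\omega\otimes\ca O(d(M+\delta H))\big). \]
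The sheaf $\operatorname{Sym}^j\omega$ embeds in a sum of $\binom{j+g-1}{g-1}$ copies of $\ca O(jH)$. Summing over $j<\epsilon d$, we find that the number of linear conditions is at most
\[ \binom{\epsilon d+g-1}{g}\;h^0\big(W',d(M+\delta H+\epsilon H)\big). \]
The class $M+\delta H+\epsilon H$ is nef and $\preceq L+5\epsilon H$. Since $L^2=0$, its square is at most $c_1\epsilon$. So the number of conditions is at most $c_1\epsilon^{g+1}d^{g+2}+o(d^{g+2})$.

As $g\ge2$, we have $\epsilon^{g+1}\le\epsilon^3$. For large $r$ we have $c_1\epsilon^3<\delta\,L\cdot H$, and the lemma follows from \eqref{eq:sections}.
\end{proof}

\subsection{Proof of the technical lemma}

Suppose that, for every $b$, the point $x$ is isolated in the zero locus of $p^bP$. Take $r$, $d$ and $\theta$ as in Lemma \ref{lem:aux}. By Lemma \ref{lem:dense} there is a power $N$ of $p$ with $\theta(NP)\ne0$. Let $N'$ be the power of $p$ with
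\begin{equation}\label{eq:ratio}
\delta^{-1/2}\le N'/N<p\,\delta^{-1/2}.
\end{equation}

We work on a smooth blow-up $W''$ of $W'$ on which $NP$ is a morphism to $\ov G{}'$ and $N'P$ is a morphism to $\ov G$. We also require that $W''$ dominates the blow-up of $W$ at $x$, and that $(N'P)^{-1}\ca I$ generates an invertible ideal. Write
\[ \mm_x\,\ca O_{W''}=\ca O(-E),\qquad (N'P)^{-1}\ca I\cdot\ca O_{W''}=\ca O(-E'). \]

\medskip\noindent\emph{An effective class.}
Let $Z$ be the divisor of $(NP)^*\theta$. By \eqref{eq:tate} and \eqref{eq:M},
\[ \tfrac1d Z=\delta M(2^nNP)+M\preceq 2N^2L+5\delta H . \]
Near $x$ the section $NP$ pulls $\ca I$ back into $\mm_x^N$, by \eqref{eq:frob}. Since $\theta$ vanishes to order $\epsilon d$ along the zero section, the divisor $Z-\epsilon dN E$ is effective.

\medskip\noindent\emph{A nef class.}
The class $\alpha=M(N'P)-E'$ is globally generated, because $\ca M\otimes\ca I$ is. We claim that $\alpha\cdot E\ge N'$.

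Near $x$, the pullbacks along $N'P$ of the sections of $\ca M\otimes\ca I$ form a linear system on $W$. By hypothesis $x$ is an isolated base point. By \eqref{eq:frob} all members have multiplicity at least $N'$ at $x$. A general member of the induced base point free subsystem of $|\alpha|$ contains no exceptional curve. Over a neighborhood of $x$ it is therefore the strict transform of a curve of multiplicity at least $N'$ at $x$. This proves the claim.

\medskip\noindent\emph{The intersection.}
As $\alpha$ is nef and $E'$ is effective, we obtain from \eqref{eq:tate} that
\[ \epsilon NN'\le\tfrac1d\,\alpha\cdot Z\le(N'^2L+2H)\cdot(2N^2L+5\delta H)\le c_2(\delta N'^2+N^2). \]
The last inequality uses $L^2=0$. Dividing by $NN'$ and using \eqref{eq:ratio} gives
\[ \epsilon\le c_2(p+1)\,\delta^{1/2}, \]
that is, $2^r\le c_2(p+1)$. This is false for large $r$, and Theorem \ref{thm:tech} is proved. \qed

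\section{Proofs of the main results}\label{sec:proofs}

\subsection{A reduction}\label{sec:reduction}

We first show that, for any given $k$, Theorem \ref{thm:big} follows from the next statement.

\begin{proposition}\label{prop:main}
Under Assumption \ref{ass}, the point $P$ descends to a curve.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:big}, given Proposition \ref{prop:main}]
If $(A,P)$ is defined over the function field of a curve, then $L(P)$ comes from that curve, so $L(P)^2=0$. On an elliptic surface the map $[2]$ has degree $4$ and multiplies the invariant bundle by $4$, so this bundle has square zero. Hence $L(P)^2=0$ when $g=1$. Adding a constant factor with a constant point does not change $L(P)$. By Lemma \ref{lem:basic}(1), all special points satisfy $L(P)^2=0$.

Conversely, assume that $L(P)^2=0$. Being special is preserved under homomorphisms and does not change when $P$ is replaced by a positive multiple. By Lemma \ref{lem:basic}(1) and Poincar\'e reducibility we may therefore assume that $P$ generates $A$, and that $A=A_1\times A_0$ with $A_1$ traceless and $A_0$ defined over $k$. Write $P=(P_1,P_0)$. For a product polarization we have $L(P)=L(P_1)+L(P_0)$. Both summands are nef, so all their intersection numbers vanish.

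The point $P_0$ is a morphism $W\to A_0$, and $L(P_0)$ is the pullback of an ample class. If this morphism is not constant, its image is a curve and $L(P_0)$ is numerically a positive multiple of the fiber class. Then Lemma \ref{lem:basic}(2) applies to $P$. If it is constant, we may replace $(A,P)$ by $(A_1,P_1)$.

So let $A$ be traceless. If $g\le1$, then $P$ is of elliptic type. If $L(P)\cdot H=0$, we apply Lemma \ref{lem:basic}(2) to a pencil in $|H|$. In the remaining case Assumption \ref{ass} holds.
\end{proof}

The assumption and the conclusion of Proposition \ref{prop:main} are invariant under isogeny.

\subsection{The height does not jump}\label{sec:nojump}

In this subsection and the next, $k=\Fp$. We assume that $A$ is principally polarized and that $W$ is as in Proposition \ref{prop:unif}.

\begin{proposition}\label{prop:nojump}
Under Assumption \ref{ass}, the height jumps nowhere on $W$.
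\end{proposition}

We argue by contradiction. Suppose that the height jumps at $x$, and keep the notation of Section \ref{sec:degen}. Replacing $P$ by a multiple and translating $\wt P$ by a period, we may assume that $y(1,1)=0$, that is, $a_2=-a_1$.

We identify $\Hom(\Lambda,\qq)$ with $\Lambda_\qq$ by means of the positive definite form $\beta_1+\beta_2$. Then $\beta_1$ becomes a self-adjoint endomorphism $\Phi$ with eigenvalues in $[0,1]$, and $a_1$ becomes a vector $w$. We have $w\neq0$ because $y$ is not constant. In this notation
\begin{equation}\label{eq:orders}
\ord_s\iota=\Phi,\qquad\ord_t\iota=1-\Phi,\qquad\ord_s\wt P=w,\qquad\ord_t\wt P=-w .
\end{equation}
Put $\UU=(R^\circ)^\times\otimes\qq$, so that $\Lambda_\qq\otimes\UU=T(R^\circ)\otimes\qq$ is a subspace of $\wt G(R^\circ)\otimes\qq$. For rational $\tau<1$ put $w_\tau=(1-\tau\Phi)^{-1}w$.

\begin{lemma}\label{lem:line}
For every rational $\tau<1$ we have $\wt P+\tau\,\iota(w_\tau)\in w_\tau\otimes\UU$.
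\end{lemma}

\begin{proof}
Write $1-\tau=m_1/m_2$ with $m_1,m_2$ coprime positive integers, and put $z=s^{m_2}/t^{m_1}$. By \eqref{eq:orders}, the element in question has orders $w_\tau$ and $-(1-\tau)w_\tau$. Hence a positive multiple of it is represented by a point
\[ \wt Q=q+\chi(z),\qquad q\in\wt G(R), \]
where $\chi$ is a non-zero cocharacter of $T$ proportional to $w_\tau$, and $\wt Q$ lifts a positive multiple $Q$ of $P$. Since $\wt G(k)$ is a torsion group, we may assume that $q$ vanishes at $x$. Let $\ov q$ be the image of $q$ in $\wt G'=\wt G/\chi(\Gm)$. It suffices to show that $\ov q$ is torsion.

Blow up crossing points above $x$ until the divisor $E_\tau$ of the monomial valuation with weights $(m_1,m_2)$ appears. For $\zeta\in k^\times$ let $x_\zeta\in E_\tau$ be the point where $z=\zeta$. It lies on no other boundary component. The part of lowest weight of a non-zero $u\in R$ is a monomial times a non-zero polynomial in $z$. So there is a constant $c(u)$ such that, for all but finitely many $\zeta$, every trait passing through $x_\zeta$ satisfies
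\begin{equation}\label{eq:generic}
v(u)\le c(u)\,v(\mm)<\infty .
\end{equation}

Since $z$ is a unit at the generic point of $E_\tau$, the point $Q$ extends to a section of $G$ there, and hence near almost every $x_\zeta$. Its value at $x_\zeta$ is $\chi(\zeta)$, which has a finite order $e$ prime to $p$. Theorem \ref{thm:tech}, applied to $eQ$, gives a curve through $x_\zeta$ along which $p^beQ$ vanishes for some $b$. This curve is not $E_\tau$, because $Q$ is not torsion on $E_\tau$. So one of its branches defines a trait $V_\zeta$ through $x_\zeta$. Over this trait
\[ p^be\,\wt Q\in\iota(\Lambda)\cap\wt G(V_\zeta)=0 . \]
Thus $\ov q$ is torsion in $\wt G'(V_\zeta)$. It lies in the kernel of reduction, so its order is a power $p^{b(\zeta)}$.

We now bound $b(\zeta)$. The union of the irreducible components of $\wt G'[p]$ other than the zero section meets the zero section in a proper closed subscheme of $\Spec R$. Let $u\ne0$ be in the ideal of this subscheme. If $b(\zeta)\ge1$, then $p^{b(\zeta)-1}\ov q$ is a non-zero $p$-torsion point over $V_\zeta$. The ideal of $V_\zeta$ defining its zero locus therefore contains $u$. By \eqref{eq:frob} we get $p^{b(\zeta)-1}v(\mm)\le v(u)$. By \eqref{eq:generic}, there is a $b_0$ with $b(\zeta)\le b_0$ for almost all $\zeta$.

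So $p^{b_0}\ov q$ vanishes over $V_\zeta$ for almost all $\zeta$. Applying \eqref{eq:generic} once more, we see that the ideal of its zero locus in $R$ has no non-zero element. Hence $p^{b_0}\ov q=0$.
\end{proof}

\begin{lemma}\label{lem:monomial}
We have $\wt G=T$ and $\Lambda_\qq=\qq[\Phi]w$. There are $u_0,u_1\in\UU$, with the same orders as $s/t$ and $t$ respectively, such that in $T(R^\circ)\otimes\qq$
\begin{equation}\label{eq:monomial}
\wt P=w\otimes u_0,\qquad\iota(\gamma)=\Phi\gamma\otimes u_0+\gamma\otimes u_1\quad(\gamma\in\Lambda).
\end{equation}
\end{lemma}

\begin{proof}
Put $\Lambda'=\qq[\Phi]w$. Any infinite set of values of $\tau$ gives vectors $w_\tau$ spanning $\Lambda'$. Indeed, a linear form killing them kills the rational function $\tau\mapsto w_\tau$, and hence all its Taylor coefficients $\Phi^iw$.

Lemma \ref{lem:line} for $\tau=0$ gives $\wt P=w\otimes u_0$. For $\tau\ne0$ it then gives $\iota(\Lambda')\subset\Lambda'\otimes\UU$. Define $\Psi\colon\Lambda'\to\Lambda'\otimes\UU$ by $\Psi(\gamma)=\iota(\gamma)-\Phi\gamma\otimes u_0$. As $w=w_\tau-\tau\Phi w_\tau$, Lemma \ref{lem:line} says that $\Psi(w_\tau)\in w_\tau\otimes\UU$ for $\tau\ne0$.

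Composing $\Psi$ with a linear form on $\UU$ gives an endomorphism of $\Lambda'$ having all these $w_\tau$ as eigenvectors. Infinitely many $\tau$ give the same eigenvalue, so the endomorphism is a scalar. Therefore $\Psi(\gamma)=\gamma\otimes u_1$ for some $u_1\in\UU$. This proves \eqref{eq:monomial} on $\Lambda'$. The orders of $u_0$ and $u_1$ are read off from \eqref{eq:orders}.

Choose a trait with $R\to V$ injective, so that $F\subset\Omega$. Let $T'\subset T$ be the subtorus with cocharacter space $\Lambda'$. A subgroup $\Lambda''$ of finite index in $\Lambda\cap\Lambda'$ is mapped by $\iota$ onto a lattice of full rank in $T'(\Omega)$. Hence $T'/\iota(\Lambda'')$ is a proper rigid analytic group. Its image in $A_\Omega$ is a closed analytic subgroup, and so is algebraic, of dimension at most $\dim\Lambda'$. It contains a positive multiple of $P$. Since $P$ generates $A$, we get
\[ g\le\dim\Lambda'\le\dim T\le g, \]
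which finishes the proof.
\end{proof}

Let $\lambda=\det\omega$. A power of $\lambda$ is the pullback of an ample line bundle on the minimal compactification of the moduli space \cite[V.2]{fc}. So $\lambda$ is nef, and it is big if the moduli map of $A$ is generically finite.

\begin{lemma}\label{lem:moduli}
The moduli map of $A$ is generically finite.
\end{lemma}

\begin{proof}
Otherwise $A$, with its level structure, comes from the function field $k(C)\subset F$ of a smooth projective curve, over which it has semistable reduction.

For rational $\tau\in[0,\frac12]$ let $v_\tau$ be the monomial valuation with weights $(1-\tau,1)$. It is centered at one of the finitely many points of bad reduction on $C$. So infinitely many $\tau$ give the same center. Let $\varpi$ be a uniformizer there. The valuation pairing on the periods scales with the ramification index. Hence for these $\tau$
\[ \det(1-\tau\Phi)=\kappa\,v_\tau(\varpi)^g, \]
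with $\kappa$ independent of $\tau$. The function $\tau\mapsto v_\tau(\varpi)$ is piecewise affine with finitely many pieces. So the polynomial $\det(1-\tau\Phi)$ is the $g$-th power of an affine function, and $\Phi$ has only one eigenvalue. Being self-adjoint, $\Phi$ is a scalar. This contradicts $\dim\qq[\Phi]w=g\ge2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nojump}]
For a suitable $e\ge1$, the elements $(u_0u_1)^e$ and $u_1^e$ of $\UU$ are represented by elements $s',t'\in R$ that equal $s^e$ and $t^e$ up to units. Then $R$ is finite over $k[[s',t']]$. Fix a prime $\ell\ne p$, and consider the two embeddings of $k[[s',t']]$ in $k(z)[[\varpi]]$ given by
\[ j_1(s',t')=(z\varpi,\varpi),\qquad j_2(s',t')=(z^\ell\varpi^\ell,\varpi^\ell). \]
They extend to injective traits $j_1,j_2\colon R\to V$, with $V$ finite over $k(z)[[\varpi]]$. Let $(A_i,P_i)$ be the base change of $(A,P)$ along $j_i\colon F\to\Omega$.

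By \eqref{eq:monomial} we have $j_2\wt P=\ell\,j_1\wt P$ and $j_2\iota=\ell\,j_1\iota$ in $T(\Omega)\otimes\qq$. The group $T(\Omega)$ has no $p$-torsion. So these identities hold in $T(\Omega)$ after multiplication by an integer $m\geq1$ prime to $p$. Multiplication by $m\ell$ on $T$ then induces an isogeny
\[ \varphi\colon A_1=T/j_1\iota(\Lambda)\longrightarrow A_2=T/j_2\iota(\Lambda), \]
which acts on the period lattice $\Lambda$ as multiplication by $m$. It satisfies $\varphi(P_1)=mP_2$. It pulls the principal polarization back to $m^2\ell$ times the principal polarization. In particular its degree is prime to $p$.

It follows that the polarized abelian variety $A_2$ is defined over the algebraic closure of $j_1F$. By Lemma \ref{lem:moduli}, the field $j_2F$ is algebraic over $j_1F$. So there is a smooth projective surface with two generically finite morphisms $\pi_1,\pi_2$ to $W$, inducing $j_1$ and $j_2$, over whose function field $\varphi$ is defined.

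Take for $\ca L$ a bundle defining a multiple of the principal polarization. The properties of $\varphi$ give
\[ \pi_2^*L=\ell\,\pi_1^*L. \]
Moreover $\varphi$ extends to the semi-abelian schemes \cite[I.2.7]{fc}. As its degree is prime to $p$, it induces an isomorphism of Lie algebras, so
\[ \pi_2^*\lambda=\pi_1^*\lambda . \]
Since $\lambda^2>0$, the second equality gives $\deg\pi_1=\deg\pi_2$. Intersecting the two equalities now gives $L\cdot\lambda=\ell\,L\cdot\lambda$. But $L\cdot\lambda>0$, because $\lambda$ is big, $L$ is nef and $L\cdot H>0$. This is a contradiction.
\end{proof}

\subsection{The constant field $\Fp$}

\begin{proof}[Proof of Proposition \ref{prop:main} for $k=\Fp$]
By Proposition \ref{prop:nojump} and Lemma \ref{lem:extend}, we may assume that $P$ is a section of $G$ over all of $W$. Then $M(2^nP)=4^nP^*\ca L+H$, so $L=P^*\ca L$ is an ordinary line bundle.

For every closed point $x$ the value $P(x)$ is torsion. By Theorem \ref{thm:tech}, the point $x$ lies on a curve $Y$ along which $P$ is torsion. Such a curve has $L\cdot Y=0$. So there are infinitely many irreducible curves with $L\cdot Y=0$.

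By the Hodge index theorem, the intersection form on the real N\'eron--Severi space induces a negative definite form on $L^\perp/L$. Distinct curves have non-negative intersection. A negative definite space of dimension $d$ contains at most $2d$ non-zero vectors with pairwise non-negative products. Hence all but finitely many of our curves are numerically proportional to $L$.

Take two of these, $Y_1$ and $Y_2$. They are disjoint, since $L^2=0$. A numerically trivial line bundle on $W$ is torsion, because $k=\Fp$. So positive multiples of $Y_1$ and $Y_2$ are linearly equivalent. They span a base point free pencil whose fiber class $f$ satisfies $L\cdot f=0$. We conclude by Lemma \ref{lem:basic}(2).
\end{proof}

By Section \ref{sec:reduction}, Theorem \ref{thm:big} is now proved for $k=\Fp$.

\subsection{Arbitrary constant fields}\label{sec:general}

We use the following results.
\begin{enumerate}
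\item[(a)] (Oort \cite{oort}.) Every isogeny class of $p$-divisible groups over an algebraically closed field of characteristic $p$ contains a \emph{minimal} group $X$, defined over $\Fp$. A $p$-divisible group over such a field whose $p$-kernel is isomorphic to $X[p]$ is isomorphic to $X$.
\item[(b)] (Zarhin, Mori; see \cite[XII.2]{mb}.) For an abelian variety $A$ over a finitely generated field of characteristic $p$ and a prime $\ell\neq p$, the Galois module $V_\ell A$ is semisimple. Its endomorphism algebra is spanned by the endomorphisms of $A$ defined over that field.
\item[(c)] (\cite[Theorem 8.18.2]{katz}.) Consider a lisse $\ell$-adic sheaf on a smooth family with geometrically connected fibers over a normal variety. Over a dense open subset of the base, the geometric monodromy group of the fibers equals that of the generic fiber.
\end{enumerate}

\begin{proof}[Proof of Proposition \ref{prop:main}]
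After an isogeny we may assume that $A[p^\infty]$ is geometrically isomorphic to a minimal group $X$. We choose a polarization and a full level structure of level at least $3$ and prime to $p$. After a finite extension of $F$ we also choose an isomorphism $A[p]\simeq X[p]$.

These data, the point $P$ and the data of Section \ref{sec:adelic} spread out over a smooth variety $\Sigma$ over $\Fp$ with function field contained in $k$. For a closed point $\sigma\in\Sigma$ we get a surface $U_\sigma$ over $\Fp$ and a pair $(A_\sigma,P_\sigma)$ over its function field $F_\sigma$.

\medskip\noindent\emph{Step 1: $L(P_\sigma)^2=0$.}
Take a discrete valuation ring of $\Fp(\Sigma)$ dominating $\ca O_{\Sigma,\sigma}$ (if $\Sigma$ is a point there is nothing to prove). Over this ring, the closure of the section $2^nP$ in $\ov G$ is flat. Its special fiber contains the closure of $2^nP_\sigma$ as a component. Since $\ca M$ is ample on the fibers, we get $M(2^nP_\sigma)^2\le M(2^nP)^2$. Now divide by $16^n$ and let $n\to\infty$.

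\medskip\noindent\emph{Step 2: after shrinking $\Sigma$, the point $P_\sigma$ generates $A_\sigma$.}
Descend $U$, $A$ and $P$ to a finitely generated subfield of $k$. Let $\Pi$ be the fundamental group of the descended surface, and let $\Pi_0\subset\Pi$ be the geometric fundamental group. Let $\xi\in H^1(\Pi_0,V_\ell A)$ be the Kummer class of $P$. We claim that the left ideal
\[ J=\{e\in\End_{\Pi_0}(V_\ell A) : e\xi=0\} \]
is zero.

By (b) the module $V_\ell A$ is semisimple under $\Pi$, and hence under its normal subgroup $\Pi_0$. So $J$ consists of all $e$ vanishing on $V'=\bigcap_{e\in J}\ker e$. The subspace $V'$ is $\Pi$-stable, since $\xi$ is $\Pi$-invariant. If $J\neq0$, then (b) provides a non-zero $e\in\End(A)\otimes\qq_\ell$ vanishing on $V'$, so that $e\xi=0$. As $A$ is traceless, $A(F)$ is finitely generated by the Lang--N\'eron theorem. The Kummer map is therefore injective after tensoring with $\qq_\ell$, and $eP=0$ in $A(F)\otimes\qq_\ell$. This is impossible: evaluation at $P$ is injective on $\End(A)$, because $P$ generates $A$. The claim follows.

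The claim depends only on the image of $\Pi_0$ in the affine group of $V_\ell A$. By (c) it holds for $(A_\sigma,P_\sigma)$ after shrinking $\Sigma$. Then no non-zero endomorphism of $A_\sigma$ over $F_\sigma$ kills a positive multiple of $P_\sigma$. The Zariski closure of $\zz P_\sigma$ is a smooth subgroup defined over $F_\sigma$. By Poincar\'e reducibility it equals $A_\sigma$.

\medskip\noindent\emph{Step 3: $(A_\sigma,P_\sigma)$ is defined over a field of transcendence degree one.}
By Step 1 and Theorem \ref{thm:big} over $\Fp$, the point $P_\sigma$ is special. It is not of elliptic type, by Step 2 and because constant points are torsion. So $mP_\sigma=\varphi(P_0)$ for a homomorphism $\varphi\colon A_0\to A_\sigma$, where $(A_0,P_0)$ is defined over an algebraically closed field $F_0$ of transcendence degree one.

By Step 2 the map $\varphi$ is surjective. Hence there is an isogeny $\psi\colon A_0'\to A_\sigma$ with $A'_0$ defined over $F_0$. By (a) we have $A_\sigma[p^\infty]\simeq X$ geometrically. Homomorphisms between $p$-divisible groups do not change under extension of algebraically closed fields. So the homomorphism $A'_0[p^\infty]\to X$ induced by $\psi$ is defined over $F_0$, and hence so is the $p$-part of $\ker\psi$. The same is clear for the prime-to-$p$ part. Thus $A_\sigma$ is defined over $F_0$. As $F_0$ is algebraically closed, so are its polarization, its level structure, the map $\varphi$, and finally $P_\sigma$.

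\medskip\noindent\emph{Conclusion.}
Consider the moduli map of $(A,P)$, from $U$ to the universal abelian scheme over the fine moduli space. If it were generically finite, the same would hold on $U_\sigma$ for general $\sigma$, contrary to Step 3. So $(A,P)$ is defined over a field of transcendence degree at most one over $k$, and $P$ descends to a curve.
\end{proof}

This completes the proof of Theorem \ref{thm:big}.

\subsection{Small points}

\begin{proof}[Proof of Theorem \ref{thm:small}]
The data $(S,\ca A,P)$ are defined over a finite extension $K_1$ of $K$. Let $F$ be a finite extension of $K_1(S)$ having a model $W$ with a morphism to $B$. Let $f$ be the fiber class. After shrinking $U$, its generic fiber $U_K$ maps to $S$, and $G$ restricted to $U_K$ is the pullback of $\ca A$. All but finitely many $s\in S(\ov K)$ lie under a closed point of $U_K$. If $Y\subset W$ is the closure of this point, then
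\[ h(s)=\frac{L(P)\cdot Y}{f\cdot Y}. \]
Each $Y$ arises from only finitely many $s$.

Put $\delta=4^{-n}$ and $M_n=\delta M(2^nP)$. By \eqref{eq:tate} and Theorem \ref{thm:big} we have $M_n^2\ge L(P)^2>0$, while $M_n\cdot H$ and $M_n\cdot f$ are bounded independently of $n$. So for large $n$ and small rational $\epsilon>0$, the class
\[ \Delta=M_n-2\delta H-\epsilon f \]
satisfies $\Delta^2>0$ and $\Delta\cdot M_n>0$. By Riemann--Roch, a positive multiple of $\Delta$ is represented by an effective divisor. If $Y$ meets $U$ and is not a component of this divisor, then \eqref{eq:tate} gives
\[ L(P)\cdot Y\ge(M_n-2\delta H)\cdot Y\ge\epsilon\,f\cdot Y . \]
Hence $h(s)\ge\epsilon$ for all but finitely many $s$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:zhang}]
The generic fiber $A$ is simple and traceless of dimension at least two, and $P$ is not torsion. So $P$ is not of elliptic type. If $P$ descended to a curve, the homomorphism $A_0\to A$ would be surjective. Then $A$ would be isogenous to an abelian subvariety of $A_0$, which is defined over $F_0$. This is excluded, so Theorem \ref{thm:small} applies.
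\end{proof}

\end{document}
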